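\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\FDP}{FDP}
\DeclareMathOperator{\FDR}{FDR}
\DeclareMathOperator{\BH}{BH}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title{Resampling-based control of the false discovery rate under unknown dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}
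\maketitle

\begin{abstract}
We test the $K$ coordinates of the centre of a symmetric random vector from $n$ independent observations, where $K$ may be far larger than $n$. We construct two resampling procedures whose false discovery rate is at most $\alpha$ in finite samples, for every dependence between the coordinates and without moment assumptions. For sub-Gaussian data, with $\log K$ at most a small power of $n$, both adapt to the dependence. The first recovers the Benjamini--Hochberg procedure at the level one would choose knowing the correlation matrix. The second is based on one-dimensional integrals, and recovers a conditional calibration procedure that knows this matrix. In particular, for uncorrelated coordinates, and for one-sided tests with nonnegative correlations, both contain the Benjamini--Hochberg rejections at level $(1-o(1))\alpha$ with high probability. Validity under arbitrary dependence thus no longer costs the logarithmic factor of Benjamini and Yekutieli in these cases.
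\end{abstract}

\section{Introduction}

Let $\bY=(\bY^1,\dots,\bY^n)$ be independent random vectors in $\R^K$, symmetric about a common centre $\mu$. The dimension $K$ may be far larger than $n$, and nothing is known about the dependence between the coordinates. We test simultaneously the hypotheses $\phi(\mu_k)=0$, where $\phi(t)=\max(t,0)$ for one-sided tests and $\phi(t)=|t|$ for two-sided tests. Write $H(\mu)=\{k:\phi(\mu_k)=0\}$ and $\FDP(H,\cR)=|H\cap\cR|/\max(1,|\cR|)$. We look for a large rejection set $\cR$ whose false discovery rate satisfies, for fixed $n$ and $K$,
\begin{equation}\label{goal}
\FDR(\cR):=\E\,\FDP(H(\mu),\cR)\le\alpha .
\end{equation}

The benchmark is the Benjamini--Hochberg (BH) procedure \cite{BH95}. At level $a$, its FDR is at most $a$ for independent $p$-values, and for one-sided Gaussian statistics with known variances and nonnegative correlations. Under arbitrary dependence the bound is $a\ell(K)$, where $\ell(K)=\sum_{r=1}^K1/r$ \cite{BY01}. Some correction is needed even for Gaussian statistics: BH can exceed its level \cite{Dob26}, by a factor that is unbounded as $a\to0$ \cite{Lei26}. The right level therefore depends on the unknown dependence.

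For the family-wise error rate, resampling adapts to the dependence while keeping a finite-sample guarantee \cite{ABR07,ABR10}. The attempt to do the same for the FDR goes back to Yekutieli and Benjamini \cite{YB99}, and leads to the following question.
\begin{quote}
Is there a procedure that satisfies \eqref{goal} for every dependence structure, and that asymptotically loses nothing against BH on the structures for which BH is valid, even when $K\gg n$?
\end{quote}

We answer it positively, using the idea behind Proposition 3.1 of Arlot, Blanchard and Roquain \cite{ABR07}. For weights $W\in\R^n$ with average $\ol W$,
\begin{equation}\label{key}
\frac1n\sum_{i=1}^nW_i(\bY^i-\mu)=\frac1n\sum_{i=1}^nW_i(\bY^i-\ol\bY)+\ol W\,(\ol\bY-\mu).
\end{equation}
By symmetry, the left-hand side gives an exact calibration, but it cannot be computed. The first term on the right can be computed. The unknown error $\ol\bY-\mu$ enters with a small coefficient, so a crude confidence region for it is enough. We use this in two ways.
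\begin{enumerate}
\item With Rademacher weights, $\ol W$ is close to $0$ and \eqref{key} imitates a new noise vector. We use it to estimate the worst FDR of BH over all centres, and we choose the level accordingly.
\item With weights such that $\ol W$ is close to $1$, \eqref{key} imitates a small displacement of the observed mean, and the coefficient of the error becomes $1-\ol W$. We build paths of such weights along which the conditional law of the data is explicit, and we calibrate each hypothesis on its own path.
\end{enumerate}

Method 2 builds on the conditional calibration of Fithian and Lei \cite{FL22}, which requires the dependence to be fully or partly known. Sarkar \cite{Sar23} and Ghosh and Sarkar \cite{GS26} modify BH for two-sided tests in Gaussian models, the latter also considering unknown covariances. Dimension-free bounds for BH with Gaussian statistics are studied in \cite{SG26,Wei26}; by \cite{Lei26}, such bounds cannot give the nominal level for all correlations. The general corrections of \cite{BY01,BR08,WR22,XR23} do not learn the dependence. Among resampling methods, the guarantee of \cite{YB99} assumes that null and non-null statistics are independent, and those of \cite{RSW08,LS14} are asymptotic. Permutation bounds on the FDP \cite{Mei06,HSG19} hold in finite samples, but to deduce \eqref{goal} one must split $\alpha$ between the bound and its failure probability. To our knowledge, the question above was open even for Gaussian data.

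The following notation is used throughout.
\begin{itemize}
\item We fix $\alpha\in(0,1/2)$ and put $L=\log(2Kn/\alpha)$ and $x=2\sqrt L$. We assume $n\ge4L$; otherwise our procedures reject nothing. Then $L\ge4$ and $\ell(K)\le L$.
\item $\xi^i=\bY^i-\mu$, and $\bY_k,\xi_k\in\R^n$ are the $k$-th rows of the matrices $\bY,\xi$. With $\wh\sigma_k^2=n^{-1}\sum_i(\bY^i_k-\ol\bY_k)^2$, we set
\[
T_k=\frac{\sqrt n\,\ol\bY_k}{\wh\sigma_k},\qquad
D_k=\frac{\sqrt n\,(\ol\bY_k-\mu_k)}{\wh\sigma_k},\qquad
\wh Z_k(W)=\sum_{i=1}^nW_i\,\frac{\bY_k^i-\ol\bY_k}{\sqrt n\,\wh\sigma_k}.
\]
Our crude confidence region corresponds to the event $\Omega=\{\|D\|_\infty\le x\}$.
\item For $q\in(0,\infty)^K$, let $M_A(q,u)=|\{k\in A:q_k\le u\}|$, and omit $A$ when it is $\{1,\dots,K\}$. The BH procedure at level $a>0$ is given by
\begin{gather*}
R_a(q)=\max\{r\in\R_+:M(q,ar/K)\ge r\},\\
\BH_a(q)=\{k:q_k\le aR_a(q)/K\}.
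\end{gather*}
This set has $R_a(q)$ elements.
\item $\Phi'$ and $\ol\Phi$ are the standard normal density and upper tail. Let $\kappa=1$ for one-sided and $\kappa=2$ for two-sided tests. The $p$-value of a statistic $t$ is $p(t)=\kappa\ol\Phi(\phi(t)\wedge x)$, and $p$ acts coordinatewise on vectors.
\end{itemize}
For $Ke^{-2L}\le a<1/2$, the truncations in $p$ do not change $\BH_a(p(T))$. This set then contains the one obtained from Student $p$-values, which are more conservative.

We consider three assumptions on the data.
\begin{itemize}
\item[(SA)] Symmetry: the $\bY^i$ are independent, $\xi^i\sim-\xi^i$, and each $\bY^i_k$ has no atom.
\item[(TA)] Light tails: (SA) holds, the $\bY^i$ are i.i.d.\ with variances $\sigma_k^2$ and correlation matrix $\Sigma$, and $\E\exp\big((\xi^1_k/(B\sigma_k))^2\big)\le2$ for all $k$.
\item[(GA)] Gaussianity: the $\bY^i$ are i.i.d.\ Gaussian with positive variances.
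\end{itemize}
Atoms can be removed by adding a small independent symmetric noise, and (GA) implies (TA) with $B=2$. The matrix $\Sigma$ may be singular. Assumption (TA) is used only to study power. Constants denoted by $C$ or implied by $O(\cdot)$ depend at most on $B$.

Sections 2 and 3 present the two methods, and Section 4 contains the proofs.

\section{FDR control using a resampled level}

In this section $W$ is a vector of independent Rademacher variables and $U$ is uniform on $[0,1]$, both independent of the data. Fix $\eta\in(0,1]$. The FDP of BH is discontinuous in the data, so we randomize its level slightly and set
\[
\Psi_a(H,q)=\E_U\,\FDP\big(H,\BH_{ae^{-\eta U}}(q)\big).
\]
For $a\in[e^{-L},1]$, the resampled worst-case FDR is
\begin{equation}\label{Fhat}
\wh F(a)=\sup_{e^{-L}\le b\le a}\ \sup_{m\in\R^K}\E_W\,\Psi_b\big(H(m),p(m+\wh Z(W))\big).
\end{equation}
Let $\wh a$ be the largest $a\in[e^{-L},1]$ such that
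\begin{equation}\label{ahat}
\wh F(a)+\eta\alpha\Big(1+\frac{\log a}L\Big)\le\alpha_1:=\alpha-\frac{1500\,L^{9/2}}{\alpha\eta^3\sqrt n}.
\end{equation}
The second term on the left lies in $[0,\eta\alpha]$; its role is to make $\wh a$ stable. Our first procedure is $\cR_1=\BH_{\wh ae^{-\eta U}}(p(T))$, with $\cR_1=\emptyset$ if \eqref{ahat} has no solution.

A statistician who had exactly Gaussian statistics and knew $\Sigma$ would choose the level from the function
\[
F_\Sigma(a)=\sup_{e^{-L-1}\le b\le a}\ \sup_{m\in\R^K}\E\,\FDP\big(H(m),\BH_b(p(m+\bG))\big),\quad\bG\sim\mathcal N(0,\Sigma).
\]

\begin{theorem}\label{th1}
\begin{enumerate}
\item Under (SA), $\FDR(\cR_1)\le\alpha$.
\item Under (TA), with probability at least $1-1/n$, the set $\cR_1$ contains $\BH_{ae^{-\eta}}(p(T))$ for every $a\in[e^{-L},1]$ such that
\[
F_\Sigma(a)\le(1-\eta)\alpha-\frac{CL^2}{\alpha\eta\,n^{1/24}}.
\]
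\end{enumerate}
\end{theorem}

Taking $\eta=Ln^{-1/48}$ makes the last term $O(\eta/\alpha)$, which gives the following answer to our question.

\begin{corollary}\label{cor1}
Fix $\alpha$ and $B$, let $n\to\infty$ with $\log K=o(n^{1/48})$, and take $\eta=Ln^{-1/48}$. Assume (TA) and $F_\Sigma(a)\le a$ for all $a\in[e^{-L},\alpha]$. Then, with probability at least $1-1/n$, the set $\cR_1$ contains the BH set at level $(1-o(1))\alpha$, where the $o(1)$ term is uniform over such distributions.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item By \cite{BY01}, the corollary applies if $\Sigma$ is the identity, or if the tests are one-sided and $\Sigma$ has nonnegative entries. For any other $\Sigma$, the same procedure still contains the BH set at level $(1-o(1))\alpha/\ell(K)$. Any better bound for BH on a class of Gaussian correlation matrices is inherited in the same way, without knowing that $\Sigma$ belongs to the class.
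\item Theorem \ref{th1} is an existence result. We have no efficient algorithm for the supremum over $m$, and the remainder in \eqref{ahat} is too large for realistic sample sizes. The method of Section 3 involves neither.
\end{enumerate}
\end{remark}

Each part of the theorem rests on a property of $\Psi$, which we state separately.

\subsection{Stability of the false discovery proportion}

The first property allows us to pass from one side of \eqref{key} to the other.

\begin{proposition}\label{stab}
Let $\eps\ge0$, $H\subset\{1,\dots,K\}$ and $q,q'\in(0,\infty)^K$. Suppose that for $A\in\{H,H^c\}$ and all $u\ge0$,
\begin{equation}\label{close}
M_A(q,u)\le e^\eps M_A(q',e^\eps u),\qquad M_A(q',u)\le e^\eps M_A(q,e^\eps u).
\end{equation}
Then $|\Psi_a(H,q)-\Psi_a(H,q')|\le9L\eps/\eta$ for all $a>0$. In particular, for arbitrary $a,a',q,q'$,
\begin{equation}\label{lip}
|\Psi_a(H,q)-\Psi_{a'}(H,q')|\le\frac{9L}\eta\Big(\Big|\log\frac a{a'}\Big|+\|\log q-\log q'\|_\infty\Big).
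\end{equation}
\end{proposition}

\subsection{Comparison with Gaussian statistics}

The second property relates $\wh F$ to $F_\Sigma$.

\begin{proposition}\label{comp}
Let $u^1,\dots,u^n\in\R^K$ be deterministic, and put
\[
\Delta=\sum_i\|u^i\|_\infty^3+\max_{j,k}\Big|\sum_iu^i_ju^i_k-\Sigma_{jk}\Big|.
\]
For all $a,H,m$ and all $h\in[1/n,1]$,
\[
\Big|\E\Psi_a\Big(H,p\big(m+\textstyle\sum_iW_iu^i\big)\Big)-\E\Psi_a\big(H,p(m+\bG)\big)\Big|
\le C\Big(\dfrac{L^{3/2}h}\eta+\dfrac{L^{9/2}\Delta}{h^{11}}\Big).
\]
\end{proposition}

\section{FDR control using local resampling}

The FDR is the sum over true hypotheses of $\E[\1\{k\in\cR\}/|\cR|]$. Fithian and Lei \cite{FL22} bound each term conditionally on a statistic that removes the nuisance parameters. If $T$ were Gaussian with known covariance $\Sigma$, one would condition on the line $\{T+\theta\Sigma_k:\theta\in\R\}$, where $\Sigma_k$ is the $k$-th column of $\Sigma$.

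When the covariance is unknown, conditioning on a sufficient statistic fails. Under (GA) and $\mu_k=0$, that statistic consists of the Gram matrix of the rows and of $(\ol\bY_j)_{j\ne k}$. If $K>n$ and $\Sigma$ is invertible, then $\bY_k$ is a linear combination of the other rows, with coefficients given by the Gram matrix. The statistic therefore determines $T_k$. We will condition instead on a path that depends on $\mu$, and use \eqref{key} to locate this path approximately.

\subsection{Paths of resampling weights}

The null values of $\mu_k$ allowed by the crude confidence region form the set
\[
I_k=\{c\in\R:\ \phi(c)=0,\ \sqrt n\,|\ol\bY_k-c|\le x\wh\sigma_k\}.
\]
To each $k$ and $c$ we attach weights $W(\theta)$, $\theta\in\R$, with $W(0)=(1,\dots,1)$, and a probability density $\nu$ on $\R$. We consider two choices.
\begin{enumerate}
\item \textbf{Sign path.} Draw independent standard exponential variables $E_1,\dots,E_n$. With $\beta=(\bY_k-c)/\|\bY_k-c\|_2$ and $\sign(0)=1$, let
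\[
W_i(\theta)=\sign(E_i+\theta\beta_i),\qquad\nu(\theta)\propto\exp\Big(-\sum_{i=1}^n|E_i+\theta\beta_i|\Big).
\]
\item \textbf{Rotation path.} With $\omega=\arctan((\ol\bY_k-c)/\wh\sigma_k)$, let
\[
W_i(\theta)=\cos\frac\theta{\sqrt n}+\frac{\bY^i_k-\ol\bY_k}{\wh\sigma_k}\sin\frac\theta{\sqrt n},\qquad
\nu(\theta)\propto\cos^{n-2}\Big(\omega+\frac\theta{\sqrt n}\Big),
\]
where $\nu$ is supported on $\{|\omega+\theta/\sqrt n|<\pi/2\}$.
\end{enumerate}
The first density has the form of Fisher's conditional law in the double exponential location model \cite{Fis34}. That model is the right one here because its score is the sign function. The second path uses the invariance behind rotation tests \cite{Lan05}. In both cases $\ol W(\theta)\le1$, and $S=-(\log\nu)'$ is nondecreasing on the support of $\nu$.

On $\Omega$, the statistics of the displaced sample will be bounded below by
\begin{equation}\label{lower}
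\underline T_j(W)=\frac{\big(\phi(T_j+\wh Z_j(W))-(1-\ol W)x\big)_+}{\Big(1+\frac{2x}n\big(|\wh Z_j(W)|+(1-\ol W)x\big)\Big)^{1/2}}.
\end{equation}

\subsection{The procedure and its guarantees}

Fix $\gamma\in(0,1]$ and $\eta\in[0,1]$. Let $U,V$ be uniform on $[0,1]$, independent of each other and of everything else. Put $a=\gamma\alpha e^{-\eta U}$, $s_k=\sign(T_k)$ and $\wh R_a(y)=\max(1,R_a(p(y)))$. With $\sup\emptyset=0$, define
\begin{gather*}
g_k=\sup_{c\in I_k}\int_0^\infty\frac{\nu(s_k\theta)\,d\theta}{\wh R_a\big(\underline T(W(s_k\theta))\big)},\\
\cC=\Big\{k:\ \phi(T_k)>0,\ \kappa g_k\le\Big(1-\frac1n\Big)\frac\alpha K\Big\}.
\end{gather*}
Our second procedure is $\cR_2=\cC$ if $V\wh R_a(T)\le|\cC|$, and $\cR_2=\emptyset$ otherwise. This last step is a simple form of the randomizations in \cite{FL22,XR23}.

\begin{theorem}\label{th2}
We have $\FDR(\cR_2)\le\alpha$ for sign paths under (SA), and for rotation paths under (GA).
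\end{theorem}

To measure power, consider the oracle that uses the true $\Sigma$ and treats $T$ as Gaussian:
\[
\cC^\Sigma(\alpha)=\Big\{k:\ \phi(T_k)>0,\ \kappa\int_0^\infty\frac{\Phi'(|T_k|+\theta)\,d\theta}{\wh R_a(T+s_k\theta\Sigma_k)}\le\frac\alpha K\Big\}.
\]
Let $\cR^\Sigma(\alpha)$ be this set if $V\wh R_a(T)\le|\cC^\Sigma(\alpha)|$, and $\emptyset$ otherwise. This is the calibration of \cite{FL22}, applied to each tail separately and to $p$-values (their default uses $q$-values). When we change $\alpha$ in the oracle, $a$ changes in proportion and the function $p$ stays the same.

\begin{theorem}\label{th3}
Let $\eta>0$. Put $\eps=C(L^5/n)^{1/4}$ for sign paths under (TA), and $\eps=C(L^3/n)^{1/2}$ for rotation paths under (GA), with $C$ large enough. For every $\mu$ and every $\Sigma$,
\[
\Prob\big(\cR^\Sigma(\alpha e^{-\eps})\not\subset\cR_2\big)\le\frac1n+\frac{\eps L}\eta.
\]
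\end{theorem}

The proof also gives a direct comparison with BH.

\begin{corollary}\label{cor3}
In the setting of Theorem \ref{th3}, take $\gamma=1$. Let $\delta\in[0,1/2]$, and suppose that each column of $\Sigma$ has at most $d$ off-diagonal entries with $\phi(-\Sigma_{jk})>\delta/L$. Let $\mathcal B$ be the BH set of $p(T)$ at level $\alpha e^{-\eta-\eps-8\delta}$. Then
\[
\Prob\big(\mathcal B\not\subset\cR_2\ \text{ and }\ \delta|\mathcal B|\ge d\big)\le\frac1n+\frac{(\eps+8\delta)L}\eta.
\]
\end{corollary}

\begin{remark}
\begin{enumerate}
\item For uncorrelated coordinates, or one-sided tests with nonnegative correlations, take $d=\delta=0$ and $\eta=\sqrt{\eps L}$. Then $\cR_2$ contains the BH set at level $(1-o(1))\alpha$ with probability tending to one, provided $\log K=o(n^{1/9})$ for sign paths, or $\log K=o(n^{1/5})$ for rotation paths. Nothing is assumed about the number or size of the signals. Positive $d$ and $\delta$ cover local dependence of any sign when there are many discoveries. We do not claim that our growth conditions on $K$ are optimal.
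\item For $k$ with $\phi(T_k)>0$ and $I_k\neq\emptyset$, the supremum in $g_k$ is attained at $c=0$ for two-sided tests and for rotation paths. If $\mu\ge0$ is known, one may also replace $I_k$ by $I_k\cap\{0\}$. A sign path has at most $n$ jumps, between which $\nu$ is an exponential function. With $c=0$, all the $g_k$ for sign paths are thus computed exactly in $O(nK^2\log(nK))$ operations. Any upper bound on $g_k$ preserves Theorem \ref{th2}.
\item Theorem \ref{th2} remains true if $V$ is replaced by $1$. With $\eta=0$ and rotation paths, we obtain a non-randomized procedure for $t$-tests with an arbitrary unknown covariance. Here $|\wh Z_j|\le|\theta|$ and $1-\ol W\le\theta^2/(2n)$, so both corrections in \eqref{lower} are of order $1/n$, up to powers of $x$ and $\theta$.
\end{enumerate}
\end{remark}

\subsection{Two properties of the paths}

Theorem \ref{th2} follows from the fact that $\nu$ is an exact conditional density when $c=\mu_k$.

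\begin{proposition}\label{exact}
Under the assumptions of Theorem \ref{th2}, fix $k$ and take $c=\mu_k$. There are a $\sigma$-field $\cF$, an $\cF$-measurable family $(X(\tau))_{\tau\in\R}$ of $K\times n$ matrices, and a real variable $\Theta$ with conditional density $f$ given $\cF$, such that almost surely:
\begin{itemize}
\item[(i)] $X(\Theta)=\xi$, and $f(\Theta+\theta)=\nu(\theta)$ for all $\theta$;
\item[(ii)] for almost every $\theta$ and all $j$, the $j$-th row of $X(\Theta+\theta)$ has Euclidean norm $\|\xi_j\|_2$ and average $n^{-1}\sum_iW_i(\theta)\xi^i_j$.
\end{itemize}
\end{proposition}

Theorem \ref{th3} follows from the fact that the paths stay close to the lines used by the oracle.

\begin{proposition}\label{linear}
Under the assumptions of Theorem \ref{th3}, let $\varrho=(L^3/n)^{1/4}$ for sign paths and $\varrho=L/\sqrt n$ for rotation paths. Suppose that $L/n$ is smaller than a constant depending on $B$. There is an event of probability at least $1-1/n$, independent of $(U,V)$, on which
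\[
\wh Z_j(W(\theta))=\theta\Sigma_{jk}+O(\varrho),\quad(1-\ol W(\theta))x=O(\varrho),\quad S(\theta)=t+\theta+O(\varrho)
\]
for all $j,k$, all $c\in I_k$ and all $|\theta|\le2x$, where $t=\sqrt n(\ol\bY_k-c)/\wh\sigma_k$.
\end{proposition}

\section{Proofs}

We begin with four elementary facts.

First, $\Phi'(u)/\ol\Phi(u)\le u+1$ for $u\ge0$, and $x+1\le3\sqrt L$. Hence
\begin{equation}\label{logp}
\log p(y')-\log p(y)\le3\sqrt L\,\big(\phi(y)\wedge x-\phi(y')\wedge x\big)_+\qquad(y,y'\in\R).
\end{equation}

Second, let $Z_j(W)=\sum_iW_i\xi^i_j/\|\xi_j\|_2$ and $Z=Z((1,\dots,1))$. Under (SA), Hoeffding's inequality applied conditionally on the $|\xi^i_j|$ gives $\Prob(Z_j^2>2L)\le2e^{-L}$. Since $D_j^2=Z_j^2/(1-Z_j^2/n)$ and $n\ge4L$,
\begin{equation}\label{crude}
\Prob(\Omega^c)\le2Ke^{-L}=\alpha/n.
\end{equation}

Third, let $b=ae^{-\eta U}$ with $a,\eta>0$ fixed. With the convention $0/0=1$,
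\begin{equation}\label{level}
\E_U\Big[1-\frac{R_{be^{-z}}(q)}{R_b(q)}\Big]\le\frac{zL}\eta\qquad(z\ge0).
\end{equation}
Indeed, $1-r/r'\le\ell(r')-\ell(r)$ for integers $0\le r\le r'$. The function $\psi(t)=\ell(R_{e^t}(q))$ is nondecreasing with values in $[0,L]$, so $\int_\R(\psi(t)-\psi(t-z))\,dt\le zL$. Finally, the density of $\log b$ is at most $1/\eta$.

Fourth, under (TA) we may assume $\sigma_k=1$, because the procedures are scale invariant. By Bernstein's inequality and a union bound, there is an event $\cE$ of probability at least $1-1/(2n)$ on which, for all $i,j,k$,
\[
\xi^i_j=O(\sqrt L),\qquad\ol\xi_j=O(\sqrt{L/n}),\qquad\frac1n\sum_l\xi^l_j\xi^l_k=\Sigma_{jk}+O(\sqrt{L/n}).
\]
Let $\wh\Sigma$ be the empirical correlation matrix. If $L/n$ is small, then on $\cE$
\begin{equation}\label{good}
\wh\sigma_j=1+O(\sqrt{L/n}),\qquad\wh\Sigma_{jk}=\Sigma_{jk}+O(\sqrt{L/n}),\qquad D_j=O(\sqrt L).
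\end{equation}

\begin{proof}[Proof of Proposition \ref{stab}]
Fix a level $b$, and write $R=R_b(q)$ and $R^\pm=R_{be^{\pm2\eps}}(q')$. Summing \eqref{close} over $A$ gives $M(q',e^\eps bR/K)\ge e^{-\eps}R$. By the definition of $R^+$, this implies $R^+\ge e^{-\eps}R$. In the same way, $R\ge e^{-\eps}R^-$.

Let $Q$, $Q'$ and $Q^+$ be the FDPs of $\BH_b(q)$, $\BH_b(q')$ and $\BH_{be^{2\eps}}(q')$. Then
\[
e^{-\eps}QR^-\le QR=M_H(q,bR/K)\le e^\eps M_H(q',be^{2\eps}R^+/K)=e^\eps Q^+R^+.
\]
If $R^+=0$, then $Q=0$. Otherwise, since $Q\le1$,
\[
Q\le Q^++1-e^{-2\eps}R^-/R^+\le Q^++2\eps+(1-R^-/R^+).
\]
The set $\BH_{be^{2\eps}}(q')$ is obtained by adding at most $R^+-R^-$ elements to $\BH_b(q')$, so $Q^+\le Q'+1-R^-/R^+$. In all cases, $Q\le Q'+2\eps+2(1-R^-/R^+)$.

Take $b=ae^{-\eta U}$ and apply \eqref{level} with $z=4\eps$. We get $\Psi_a(H,q)-\Psi_a(H,q')\le2\eps+8L\eps/\eta\le9L\eps/\eta$, and the roles of $q$ and $q'$ can be exchanged. For \eqref{lip}, note that $\Psi_a(H,q)=\Psi_1(H,q/a)$, and that \eqref{close} always holds with $\eps=\|\log q-\log q'\|_\infty$.
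\end{proof}

\begin{proof}[Proof of Proposition \ref{comp}]
We approximate $\psi(y)=\Psi_a(H,p(y))$ by a smooth function of a few logarithms of sums. This plays the role of the smooth maximum in \cite{CCK13}. Below, $\|\nabla^rf\|_1$ is the sum of the absolute values of all partial derivatives of order $r$.

Fix a $C^\infty$ function $\vartheta:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $J=\lfloor x/h\rfloor$. For $1\le i\le J$ and $A\in\{H,H^c\}$, put
\[
\chi_i(t)=\exp\big(-2L\,\vartheta(i-\phi(t)/h)\big),\qquad
f_{A,i}(y)=\log\Big(e^{-2L}+\sum_{j\in A}\chi_i(y_j)\Big).
\]
The function $\chi_i$ is smooth, also at $0$, because all derivatives of $\vartheta$ vanish on $[1,\infty)$. For $r=1,2,3$ we have $|\chi_i^{(r)}|\le C(L/h)^r\chi_i$, and therefore
\begin{equation}\label{df}
\|\nabla^rf_{A,i}\|_1\le C(L/h)^r.
\end{equation}
Let $f=(f_{A,i}):\R^K\to\R^{2J}$. We claim that
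\begin{equation}\label{fiber}
\|f(y)-f(y')\|_\infty\le h\quad\Longrightarrow\quad|\psi(y)-\psi(y')|\le54L^{3/2}h/\eta.
\end{equation}
To prove it, let $N_A(y,t)=|\{j\in A:\phi(y_j)\wedge x\ge t\}|$. As $(K+1)e^{-2L}\le1/(8n^2)$,
\[
N_A(y,ih)\le e^{f_{A,i}(y)}\le e^he^{f_{A,i}(y')}\le e^h\Big(N_A(y',(i-1)h)+\frac1{8n^2}\Big).
\]
The counts are integers and $1/n\le h\le1$, so $N_A(y,ih)\le e^{2h}N_A(y',(i-1)h)$. Taking $i=\lfloor t/h\rfloor$ gives $N_A(y,t)\le e^{2h}N_A(y',t-2h)$ for $t\in[h,x]$. This inequality is trivial for the other values of $t$, and it also holds with $y$ and $y'$ exchanged. By \eqref{logp}, the vectors $p(y)$ and $p(y')$ satisfy \eqref{close} with $\eps=6\sqrt Lh$. Proposition \ref{stab} gives \eqref{fiber}.

Now define $\Gamma(z)=\inf_y\{\psi(y)+\|z-f(y)\|_\infty/h\}$ on $\R^{2J}$. This function is $h^{-1}$-Lipschitz for the sup norm. By \eqref{fiber} and $0\le\psi\le1$, we have $|\Gamma\circ f-\psi|\le54L^{3/2}h/\eta$.

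Let $\Gamma_s$ be the convolution of $\Gamma$ with $\mathcal N(0,s^2\mathrm{Id})$, where $s=h^2/\sqrt J$. Then $|\Gamma_s-\Gamma|\le s\sqrt{2J}/h\le2h$. Placing one derivative on $\Gamma$ and the others on the Gaussian density gives
\[
\|\nabla^r\Gamma_s\|_1\le Ch^{-1}(J/s)^{r-1}\le CL^{3/2}h^{-8}\qquad(r=1,2,3).
\]
By \eqref{df} and the chain rule, $\widetilde\psi=\Gamma_s\circ f$ satisfies
\[
|\widetilde\psi-\psi|\le CL^{3/2}h/\eta,\qquad\|\nabla^r\widetilde\psi\|_1\le CL^{9/2}h^{-11}\quad(r=1,2,3).
\]
In $\E\widetilde\psi(m+\sum_iW_iu^i)$, replace the $W_i$ one at a time by standard normal variables. By Taylor's formula, the total change is at most $C\sup\|\nabla^3\widetilde\psi\|_1\sum_i\|u^i\|^3_\infty$. Then interpolate linearly between the covariances $\sum_iu^i(u^i)^\top$ and $\Sigma$. By Gaussian integration by parts, the change is at most $\frac12\Delta\sup\|\nabla^2\widetilde\psi\|_1$. The result follows.
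\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
By \eqref{lip} and \eqref{logp}, the suprema in \eqref{Fhat} can be restricted to countable sets, and $\wh F$ is continuous. So $\wh a$ is well defined and measurable.

1. We may assume $\alpha_1\ge0$, since otherwise $\cR_1=\emptyset$. Put $\lambda_j=\|\xi_j\|_2/(\sqrt n\,\wh\sigma_j)=(1+D_j^2/n)^{1/2}$ and $m^\circ_j=n\mu_j/\|\xi_j\|_2$. Then $H(m^\circ)=H(\mu)$, and
\[
\wh Z_j(W)=\lambda_jZ_j(W)-\ol WD_j,\qquad T_j=\lambda_j(m_j^\circ+Z_j),
\]
the first identity being \eqref{key}. On $\Omega$ we have $1\le\lambda_j\le1+2L/n$. Also $\E_W\|Z(W)\|_\infty\le\sqrt{2L}$ and $\E|\ol W|\le n^{-1/2}$. Thus, on $\Omega$,
\begin{gather}
\E_W\|\wh Z(W)-Z(W)\|_\infty\le\frac{2L}n\sqrt{2L}+\frac x{\sqrt n}\le\frac{3L}{\sqrt n},\label{err1}\\
\|\log p(T)-\log p(m^\circ+Z)\|_\infty\le3\sqrt L\cdot\frac{2Lx}n\le\frac{6L^{3/2}}{\sqrt n}.\label{err2}
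\end{gather}
Define $F^\circ$ as in \eqref{Fhat}, with $Z(W)$ in place of $\wh Z(W)$. By \eqref{lip}, \eqref{logp} and \eqref{err1},
\[
\sup_a|\wh F(a)-F^\circ(a)|\le\eps_1:=\frac{81L^{5/2}}{\eta\sqrt n}\qquad\text{on }\Omega.
\]
Define $a^\circ$ as in \eqref{ahat}, with $F^\circ$ in place of $\wh F$ and $\alpha_1+\eps_1$ in place of $\alpha_1$. Let $\mathcal A$ be the event that $a^\circ$ exists.

The function $F^\circ$, and hence $\mathcal A$ and $a^\circ$, are unchanged when any $\xi^i$ is replaced by $-\xi^i$. So is $m^\circ$. By (SA),
\begin{align}
\E\big[\1_{\mathcal A}\Psi_{a^\circ}\big(H(\mu),p(m^\circ+Z)\big)\big]
&=\E\big[\1_{\mathcal A}\E_W\Psi_{a^\circ}\big(H(m^\circ),p(m^\circ+Z(W))\big)\big]\nonumber\\
&\le\E[\1_{\mathcal A}F^\circ(a^\circ)]\le\alpha_1+\eps_1.\label{ideal}
\end{align}

Suppose that $\Omega$ holds and that $\wh a$ exists. Then $\mathcal A$ holds and $a^\circ\ge\wh a$. Put $b=a^\circ\exp(-2L\eps_1/(\eta\alpha))$. If $b\ge e^{-L}$, then $\wh F(b)\le F^\circ(a^\circ)+\eps_1$, while the second term of \eqref{ahat} is smaller at $b$ than at $a^\circ$ by $2\eps_1$. So $b$ satisfies \eqref{ahat}, and $b\le\wh a$. This also holds if $b<e^{-L}$. Hence
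\[
0\le\log(a^\circ/\wh a)\le2L\eps_1/(\eta\alpha).
\]
Given the data, the expected FDP of $\cR_1$ is $\Psi_{\wh a}(H(\mu),p(T))$ when $\wh a$ exists. Combining \eqref{lip}, \eqref{crude}, \eqref{err2} and \eqref{ideal},
\[
\FDR(\cR_1)\le\alpha_1+\eps_1+\frac{9L}\eta\Big(\frac{2L\eps_1}{\eta\alpha}+\frac{6L^{3/2}}{\sqrt n}\Big)+\frac\alpha n
\le\alpha_1+\frac{1458L^{9/2}}{\alpha\eta^3\sqrt n}+\frac{136L^{5/2}}{\eta\sqrt n}.
\]
This is at most $\alpha$, because $L\ge4$ and $\alpha<1/2$.

2. We may assume that $\zeta=L^2/(\eta n^{1/24})$ is smaller than a constant depending on $B$, since otherwise the statement is void. Then $L/n$ is small and $h=(L^9/n)^{1/24}\in[1/n,1]$. Apply Proposition \ref{comp} conditionally on the data, with $u^i_j=(\bY^i_j-\ol\bY_j)/(\sqrt n\,\wh\sigma_j)$. On $\cE$ we have $\Delta\le CL^{3/2}/\sqrt n$, so for all $a$,
\[
\wh F(a)\le F_\Sigma(a)+CL^{3/2}h/\eta\le F_\Sigma(a)+C\zeta.
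\]
Moreover, $\alpha-\alpha_1\le1500\zeta^3/\alpha\le1500\zeta/\alpha$. Every $a$ in the statement therefore satisfies \eqref{ahat}, and $\wh ae^{-\eta U}\ge ae^{-\eta}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exact}]
\emph{Sign path.} Let $\iota_i=\sign(\xi^i_k)$ and $\widetilde\xi^i=\iota_i\xi^i$. By (SA), $(\iota_i,\widetilde\xi^i)$ has the same law as $(-\iota_i,\widetilde\xi^i)$. Hence $\iota$ is a Rademacher vector independent of $\widetilde\xi$. The vector $\Lambda=(\iota_iE_i)_i$ is therefore independent of $\widetilde\xi$, with density $2^{-n}\exp(-\|\cdot\|_1)$.

The unit vector $v=(|\beta_i|)_i$ is a function of $\widetilde\xi$. Write $\Lambda=\Lambda^\perp+\Theta v$ with $\Lambda^\perp$ orthogonal to $v$, and let $\cF$ be generated by $(\widetilde\xi,\Lambda^\perp)$. Given $\cF$, the density of $\Theta$ is $f(\tau)\propto\exp(-\|\Lambda^\perp+\tau v\|_1)$. Let the $i$-th column of $X(\tau)$ be $\sign(\Lambda^\perp_i+\tau v_i)\widetilde\xi^i$. Since
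\[
\Lambda_i^\perp+(\Theta+\theta)v_i=\iota_i(E_i+\theta\beta_i),
\]
(i) holds, and the $i$-th column of $X(\Theta+\theta)$ is $W_i(\theta)\xi^i$ except at finitely many $\theta$. This gives (ii).

\emph{Rotation path.} Consider the orthonormal vectors $u=n^{-1/2}(1,\dots,1)$ and $v=(\xi_k-\ol\xi_k)/(\sqrt n\,\wh\sigma_k)$. Let $Q_\tau$ be the rotation of $\R^n$ that is the identity on $\{u,v\}^\perp$ and maps $v$ to $\cos(\tau/\sqrt n)v+\sin(\tau/\sqrt n)u$. With $\Theta=\sqrt n\,\omega$, we have $\xi_k=\|\xi_k\|_2Q_\Theta v$. As $\xi_k$ is a spherical Gaussian vector, $\|\xi_k\|_2$, $v$ and $\Theta$ are independent. The density of $\Theta$ is $f(\tau)\propto\cos^{n-2}(\tau/\sqrt n)$ on $\{|\tau|<\sqrt n\,\pi/2\}$.

By Gaussian regression, $\xi_j=\rho_j\xi_k+\xi'_j$, where the $\rho_j$ are deterministic and $(\xi'_j)_j$ is independent of $\xi_k$. The law of $(\xi'_j)_j$ is invariant under a common rotation of all its rows. So $(Q_{-\Theta}\xi'_j)_j$ is also independent of $\xi_k$. Put
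\[
\widetilde\xi_j=Q_{-\Theta}\xi_j=\rho_j\|\xi_k\|_2v+Q_{-\Theta}\xi'_j .
\]
Then $\Theta$ is independent of the $\sigma$-field $\cF$ generated by $(v,\widetilde\xi)$. Let the $j$-th row of $X(\tau)$ be $Q_\tau\widetilde\xi_j$, so that (i) holds. The $j$-th row of $X(\Theta+\theta)$ is $Q_\theta\xi_j$, and (ii) follows from $Q_{-\theta}u=W(\theta)/\sqrt n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We condition on $U$. Fix $k\in H(\mu)$ and apply Proposition \ref{exact}. Let $T(\tau)$ be the vector of statistics computed from the sample $\mu+X(\tau)$; it is defined for almost every $\tau$. Put
\[
w(\tau)=\frac1{\wh R_a(T(\tau))},\qquad g^\circ_s(\tau)=\int_0^\infty(wf)(\tau+s\theta)\,d\theta\qquad(s=\pm1).
\]
These functions are $\cF$-measurable, and $w(\Theta)=1/\wh R_a(T)$. The function $g^\circ_s$ is continuous and monotone. So, for $z>0$, the set $\{g_s^\circ\le z\}$ is a half-line or $\R$, and the integral of $wf$ over it is at most $z$. That is,
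\begin{equation}\label{calib}
\E\big[w(\Theta)\1\{g^\circ_s(\Theta)\le z\}\mid\cF\big]\le z.
\end{equation}

We now compare $g^\circ_s$ with $g_k$. Write $W=W(\theta)$ and $D'_j=\wh Z_j(W)+\ol WD_j$. By (ii) and \eqref{key}, the $j$-th row of $X(\Theta+\theta)$ has average $\wh\sigma_jD'_j/\sqrt n$ and mean square $\wh\sigma_j^2(1+D_j^2/n)$. Therefore
\[
T_j(\Theta+\theta)=\frac{T_j+\wh Z_j(W)-(1-\ol W)D_j}{\big(1+(D_j^2-D_j'^2)/n\big)^{1/2}}.
\]
On $\Omega$,
\[
D_j^2-D_j'^2\le2|D_j|\,|D_j-D'_j|\le2x\big(|\wh Z_j(W)|+(1-\ol W)x\big).
\]
As $\phi$ is nonnegative, $1$-Lipschitz and positively homogeneous, we get $\phi(T_j(\Theta+\theta))\ge\underline T_j(W)$ for all $j$. Hence $w(\Theta+\theta)\le1/\wh R_a(\underline T(W))$. On $\Omega$ we also have $\mu_k\in I_k$, so (i) gives $g^\circ_{s_k}(\Theta)\le g_k$.

When $\phi(T_k)>0$, the sign $s_k$ has $\kappa$ possible values. Applying \eqref{calib} to each of them, with $z=(1-1/n)\alpha/(\kappa K)$, yields
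\[
\E\Big[\1_\Omega\frac{\1\{k\in\cC\}}{\wh R_a(T)}\Big]\le\Big(1-\frac1n\Big)\frac\alpha K.
\]
Finally, $\E_V\FDP(H(\mu),\cR_2)\le|\cC\cap H(\mu)|/\wh R_a(T)$. We sum over $k\in H(\mu)$ on $\Omega$, bound the FDP by $1$ on $\Omega^c$, and conclude with \eqref{crude}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
We work on $\cE$. In both cases $|t|\le x$ and $L^{3/2}/n\le L/\sqrt n\le\varrho$.

\emph{Rotation path.} Here $\tan\omega=t/\sqrt n$, $\ol W(\theta)=\cos(\theta/\sqrt n)$, and
\[
\wh Z_j(W(\theta))=\sqrt n\sin\Big(\frac\theta{\sqrt n}\Big)\wh\Sigma_{jk},\qquad S(\theta)=\frac{n-2}{\sqrt n}\tan\Big(\omega+\frac\theta{\sqrt n}\Big).
\]
The three estimates follow from \eqref{good} and Taylor's formula.

\emph{Sign path.} Put $c'=\mu_k-c$ and $\lambda=\theta/\|\bY_k-c\|_2$. Then $W_i(\theta)=-1$ exactly when $E_i+\lambda(\xi^i_k+c')<0$. By \eqref{good},
\begin{equation}\label{norm}
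\|\bY_k-c\|_2^2=n\wh\sigma_k^2(1+t^2/n)=n\big(1+O(\sqrt{L/n})\big),
\end{equation}
and both $|\lambda|$ and $|c'|$ are at most a deterministic $\lambda_0=C\sqrt{L/n}$. Let $\zeta^i$ stand for $1$, $(\xi^i_j)_+$ or $(\xi^i_j)_-$, and consider
\[
A(\lambda,c')=\sum_{i=1}^n\zeta^i\,\1\{E_i+\lambda(\xi^i_k+c')<0\}.
\]

First take deterministic $\lambda,c'\in[-\lambda_0,\lambda_0]$. Given $\xi^i$, the indicator has expectation $1-\exp(-(\lambda(\xi^i_k+c'))_-)$. It follows that $\E A$ is $Cn$-Lipschitz in $\lambda$, and that
\[
\E A(\lambda,c')=n\E[\zeta^1(\lambda\xi^1_k)_-]+O(n\lambda_0^2).
\]
It also follows that the $r$-th moment of each summand is at most $\lambda_0C^rr!$. By Bernstein's inequality, with probability at least $1-2e^{-5L}$,
\[
|A-\E A|\le C\big(\sqrt{n\lambda_0L}+L\big)=O(\sqrt n\,\varrho).
\]
We take a union bound over $j,k$, the three choices of $\zeta$, the two values $c'=\pm\lambda_0$, and the points $\lambda=l\lambda_0/n$ with $l=-n,\dots,n$. The failure probability is at most $12K^2(2n+1)e^{-5L}\le1/(2n)$.

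The function $A$ is monotone in $\lambda$ on each side of $0$, and monotone in $c'$ for fixed $\lambda$. Since $n\lambda_0^2=O(L)=O(\sqrt n\,\varrho)$, we obtain
\[
A(\lambda,c')=n\E[\zeta^1(\lambda\xi^1_k)_-]+O(\sqrt n\,\varrho)
\]
simultaneously for all $\lambda,c'\in[-\lambda_0,\lambda_0]$. By symmetry $\E[\xi^1_j|\xi^1_k|]=0$, so $\E[\xi^1_j(\lambda\xi^1_k)_-]=-\lambda\Sigma_{jk}/2$. The set $P=\{i:W_i(\theta)=-1\}$ therefore satisfies
\[
|P|=O(\sqrt{nL}),\qquad-2\sum_{i\in P}\xi^i_j=n\lambda\Sigma_{jk}+O(\sqrt n\,\varrho).
\]
The three estimates now follow from \eqref{good}, \eqref{norm} and the identities
\begin{gather*}
1-\ol W=\frac{2|P|}n,\qquad\wh Z_j(W)=-\frac2{\sqrt n\,\wh\sigma_j}\sum_{i\in P}\xi^i_j+(1-\ol W)D_j,\\
S(\theta)=\sum_i\beta_iW_i(\theta)=\frac t{\sqrt{1+t^2/n}}-\frac2{\|\bY_k-c\|_2}\sum_{i\in P}(\xi^i_k+c').\qedhere
\end{gather*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
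We have $\eps=C\sqrt L\varrho$, and we may assume $\eps\le1$. For $C$ large, this makes $x\varrho$ and $L/n$ small. We work on the event of Proposition \ref{linear}, and claim that $k\in\cC$ whenever $\phi(T_k)>0$ and
\begin{equation}\label{suff}
\kappa\int_0^x\frac{\Phi'(|T_k|+\theta)\,d\theta}{\wh R_{ae^{-\eps}}(T+s_k\theta\Sigma_k)}\le\frac{\alpha e^{-\eps}}K.
\end{equation}
If $I_k=\emptyset$, then $g_k=0$. Otherwise take $c\in I_k$. We treat $s_k=1$, the other case being symmetric. Then $0<T_k\le t\le x$.

Integrating the estimate for $S$ gives $\nu(\theta)=\nu_0\Phi'(t+\theta)e^{O(x\varrho)}$ on $[-2x,2x]$, where $\nu_0=\nu(0)/\Phi'(t)$. On this interval, $\nu$ has integral at most $1$, while $\Phi'(t+\cdot)$ has integral at least $1-e^{-2L}$. Thus $\nu_0\le e^{O(x\varrho)}$, and for $C$ large,
\[
\nu(\theta)\le e^{\eps/2}\Phi'(T_k+\theta)\qquad(0\le\theta\le x).
\]
Since $S$ is nondecreasing and $S(x)\ge1$, we also have $\int_x^\infty\nu\le\nu(x)\le e^{-2L}$.

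Next, for $0\le\theta\le x$ the denominator in \eqref{lower} is $1+O(L/n)$. Hence
\[
\underline T_j(W(\theta))\wedge x\ge\phi(T_j+\theta\Sigma_{jk})\wedge x-O(\varrho).
\]
By \eqref{logp}, $p(\underline T(W(\theta)))\le e^\eps p(T+\theta\Sigma_k)$ in each coordinate. This implies $\wh R_a(\underline T(W(\theta)))\ge\wh R_{ae^{-\eps}}(T+\theta\Sigma_k)$. These bounds are uniform in $c$, so \eqref{suff} gives
\[
\kappa g_k\le\frac{\alpha e^{-\eps/2}}K+2e^{-2L}\le\frac\alpha K\Big(e^{-\eps/2}+\frac1{n^2}\Big)\le\Big(1-\frac1n\Big)\frac\alpha K.
\]
The claim is proved. In particular, $\cC'=\cC^\Sigma(\alpha e^{-\eps})$ is contained in $\cC$.

On our event, the inclusion in the theorem can thus fail only if
\[
|\cC'|/\wh R_a(T)<V\le|\cC'|/\wh R_{ae^{-\eps}}(T).
\]
Given everything except $V$, this has probability at most $1-\wh R_{ae^{-\eps}}(T)/\wh R_a(T)$. By \eqref{level}, its average over $U$ is at most $\eps L/\eta$.
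\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
Again we may assume $\eps\le1$ and work on the event of Proposition \ref{linear}. Let $b=ae^{-\eps-8\delta}$, $\mathcal B'=\BH_b(p(T))\supset\mathcal B$ and $r=|\mathcal B'|$. It suffices to consider the case where $r\ge1$ and $\delta r\ge d$.

Take $k\in\mathcal B'$. Then $p(T_k)\le br/K<1/2$, so $\phi(T_k)>0$. For $0\le\theta\le x$, all but at most $d$ indices $j\in\mathcal B'$ satisfy $\phi(T_j+s_k\theta\Sigma_{jk})\ge\phi(T_j)-x\delta/L$. By \eqref{logp}, their displaced $p$-values are at most
\[
e^{6\delta}br/K=ae^{-\eps}\cdot re^{-2\delta}/K.
\]
There are at least $r(1-\delta)\ge re^{-2\delta}$ such indices, so $\wh R_{ae^{-\eps}}(T+s_k\theta\Sigma_k)\ge re^{-2\delta}$. The left-hand side of \eqref{suff} is then at most $e^{2\delta}p(T_k)/r\le\alpha e^{-\eps}/K$. Hence $\mathcal B'\subset\cC$.

It follows that $\mathcal B\subset\cR_2$ unless $V>R_b(p(T))/R_a(p(T))$. By \eqref{level}, this has probability at most $(\eps+8\delta)L/\eta$.
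\end{proof}

\end{document}
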